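\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}
\usepackage{enumitem,algorithm}
\usepackage[noend]{algpseudocode}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\lab}{\widehat d}
\newcommand{\calR}{\mathcal R}
\newcommand{\calD}{\mathcal D}
\title{Directed SSSP in $O(m\sqrt{\log n})$ Time,\\ and Faster at Intermediate Densities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We show that single-source shortest paths (SSSP) in a directed graph with $n$ vertices, $m$ edges and nonnegative real weights can be computed deterministically in $O(n+m\sqrt{\log n})$ time and linear space. For $m=\Theta(n)$, this removes the factor $(\log\log n)^{1/4}$ from the bound of Grishin and Zabokritskiy. A Las Vegas variant runs in expected time $O(n+m+\sqrt{mn\log n}\,(\log\log n)^{O(1)})$. This saves a power of $\log n$ over earlier bounds whenever $m=\Theta(n\log^\alpha n)$ with $0<\alpha<1$. At $\alpha=1/4$, the exponent of $\log n$ drops from $3/4$ to $5/8+o(1)$.
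\end{abstract}

\section{Introduction}
Consider a directed graph with $n$ vertices, $m$ edges, nonnegative real weights and a source $s$, and put $d=m/n$. With Fibonacci heaps, Dijkstra's algorithm finds the distances from $s$ in $O(m+n\log n)$ time~\cite{FT}. Duan, Mao, Mao, Shu and Yin~\cite{DMMSY} were the first to beat this bound on sparse directed graphs. Duan, Mao, Shu and Yin~\cite{DMSY} then reached
\begin{equation}\label{eq:dmsy}
 O\!\left(n+m\sqrt{\log n}+\sqrt{mn\log n\log\log n}\right).
\end{equation}
For $m=O(n)$, the best previous bound is $O(n\sqrt{\log n}(\log\log n)^{1/4})$, due to Grishin and Zabokritskiy~\cite{GZ}. Concurrent work of Cai~\cite{Cai} has exponent $1/4+o(1)$ in place of $1/4$. At larger densities, the C-HD candidate reported in~\cite{GZ} states the bound
\begin{equation}\label{eq:chd}
 O\!\left(n+m+m\log(m/n)+m^{1/3}(n\log n)^{2/3}\right).
\end{equation}

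We use the model of~\cite{GZ}. The only operations on reals are unit-cost addition and comparison. Combinatorial data occupy words of $O(\log(n+m+2))$ bits, with unit-cost addition, subtraction, comparison, shifts and addressing. The construction of every lookup table is included in the running time. Logarithms have base two.

\begin{theorem}\label{thm:main}
In a directed graph with nonnegative real weights, the distances from a source and a shortest-path tree can be computed
\begin{enumerate}
\item deterministically, in $O(n+m)$ space and in time
\begin{equation}\label{eq:sparse}
 O\!\left(n+m\sqrt{\log n}\right);
\end{equation}
\item by a randomized algorithm that is always correct, in expected time
\begin{equation}\label{eq:dense}
 O\!\left(n+m+\sqrt{mn\log n}\,(\log\log n)^{C}\right),
\end{equation}
where $C$ is an absolute constant.
\end{enumerate}
Both bounds hold at all densities. Zero weights, loops, parallel arcs and unreachable vertices are allowed.
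\end{theorem}

Substituting a fixed power of $\log n$ for $d$ gives the following.

\begin{corollary}\label{cor:powers}
For fixed $0<\alpha<1$ and $d=\Theta(\log^\alpha n)$, directed SSSP can be solved in expected time $n(\log n)^{(1+\alpha)/2+o(1)}$.
\end{corollary}

The corresponding exponents in \eqref{eq:dmsy} and \eqref{eq:chd} are $\alpha+1/2$ and $(\alpha+2)/3$, and both are larger. Our tables become affordable only on extremely large inputs, so we make no practical claim.

Section~\ref{sec:overview} outlines the method. Sections~\ref{sec:model} and~\ref{sec:recursion} present a recursion that works with any local search obeying certain rules, and Section~\ref{sec:cost} bounds its cost. Sections~\ref{sec:sparse} and~\ref{sec:dense} supply the local searches for the two parts of Theorem~\ref{thm:main}. Section~\ref{sec:compare} compares the bounds with earlier ones, and Section~\ref{sec:conclusion} states what remains open.

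\section{The shortest-path algorithm}\label{sec:overview}
Our recursion is a variant of that of Duan et al.~\cite{DMMSY,DMSY}. Each call handles an interval of distances. It runs small local searches from its starting vertices, groups those vertices along the resulting trees, and keeps one heap item per group. This grouping goes back to work on bottleneck paths~\cite{DLX}.

The second square root in \eqref{eq:dmsy} comes from the heaps inside the local searches. The algorithms of~\cite{GZ,Cai}, and the B1 draft discussed in~\cite{GZ}, reduce it by running the recursion again inside each search; \cite{GZ} also uses lookup tables. To remove it by speeding up each search separately, one would essentially need linear-time SSSP on small graphs. We amortize over searches, using two ideas.

First, searches that return to the same small subgraph can share information. We store such subgraphs as \emph{regions}. At bounded degree, a counting argument in the style of Fredman~\cite{Fredman} gives each region a priority queue with constant amortized cost per step. At larger degree, inference in the style of Kane, Lovett and Moran~\cite{KLM} lets a search skip most arcs of a region. Information has been shared between sources before, by other means, for all-pairs shortest paths~\cite{Pettie,KKM}.

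Second, a search that moves between regions too often inspects its undirected neighborhood, ignoring weights. A small neighborhood becomes a new region and lowers a potential. A large one is added to the search tree, on the guess that it lies in the current interval. A wrong guess costs time but cannot affect correctness. A counter on each arc limits how often the arc can mislead us.

\subsection{Branch selection and output}\label{sec:driver}
We use the degree reduction of~\cite{DMSY,GZ}. Delete loops and keep a lightest arc for each ordered pair. For an integer $D\geq3$, replace each vertex by as few ports as possible, but at least one, so that each port carries at most $D-2$ of its incident arcs. If there are several ports, join them by a directed cycle of weight zero. Distances are preserved. The resulting \emph{routing graph} has no loops or parallel arcs, each vertex meets at most $D$ arcs, and its number $N$ of vertices satisfies
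\[
 n\leq N\leq\min\{n+2m/(D-2),\,2n^2\}.
\]
One port of the source takes the name $s$. Put
\begin{equation}\label{eq:parameters}
 M=ND,\qquad a=\lceil\log\log N\rceil,\qquad
 k=\left\lceil\sqrt{\frac{\log N}{D}}\right\rceil,\qquad
 \ell=\left\lceil\frac{\log N}{k}\right\rceil\leq Dk.
\end{equation}
We assume that $N$ exceeds an absolute constant, and run Dijkstra's algorithm otherwise.

For \eqref{eq:sparse}, first delete isolated vertices other than the source, and take $D=3$. Then $N=O(m+1)$, so it suffices to achieve time $O(Mk)$ and space $O(N)$.

For \eqref{eq:dense}, let $\gamma$ be the constant of Lemma~\ref{lem:merge}. If $d\leq(\log\log n)^{\gamma+2}$, then \eqref{eq:sparse} implies \eqref{eq:dense}. If $d\geq\log n/(\log\log n)^3$, then Dijkstra's bound implies it. Otherwise take $D=\lceil d\rceil$. Then $N=\Theta(n)$ and
\begin{equation}\label{eq:range}
 a^{\gamma+1}\leq D\leq(\log N)/a^2,
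\end{equation}
and it suffices to achieve expected time $Mk\,a^{O(1)}$. In both branches $k\geq a$.

Once the distances are known, a traversal from the source along the tight arcs of the input graph gives a shortest-path tree in $O(n+m)$ time. From now on we work on the routing graph.

\section{Path labels and local searches}\label{sec:model}
\subsection{Keys and tokens}
An arc of weight $x$ has \emph{length} $(x,1)$. Lengths are added coordinatewise and compared lexicographically, so every arc has positive length. We write $w$ for arc lengths and $\dist$ for distances from $s$ in this sense. Any finitely many comparisons keep their outcomes when $(x,h)$ is replaced by $x+\varepsilon h$ for small $\varepsilon>0$. Decision trees designed for real inputs therefore apply to lengths.

A \emph{key} is a pair $(c,v)$ of a length and a vertex, ordered lexicographically; $c$ is its \emph{value}. Put $\kappa(v)=(\dist(v),v)$, or $\kappa(v)=\infty$ if $v$ is unreachable. Each vertex has a label $\lab(v)\geq\dist(v)$, which never increases. The label is \emph{exact} if equality holds.

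A \emph{token} is a stored key that awaits processing. Initially the only token is $(0,s)$, the label of $s$ is zero, and all other labels are infinite. There are three operations.
\begin{itemize}
\item To \emph{settle} $u$, consider each arc $(u,v)$ and put $c=\lab(u)+w(u,v)$. If $c$ is less than the value of every earlier token at $v$, create the token $(c,v)$ and set $\lab(v)\gets\min\{\lab(v),c\}$.
\item To \emph{consume} a token $(c,v)$, remove it, and settle $v$ if $c=\lab(v)$.
\item To \emph{purge} a set of tokens, remove each $(c,v)$ with $c>\lab(v)$.
\end{itemize}
Distinct tokens have distinct keys, and a purged set has at most one token per vertex.

The algorithm keeps a nondecreasing threshold $L$, initially $(0,s)$. A vertex $v$ is \emph{past} if $\kappa(v)<L$. We will show that past vertices have exact labels. Thus $v$ is past exactly when $(\lab(v),v)<L$, and this can be tested. When a call with upper bound $B$ begins, we say that $v$ is \emph{in range} if $L\leq\kappa(v)<B$.

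\subsection{Trusted arcs and stopping}\label{sec:rules}
Each arc has an integer \emph{load}, initially zero. The arc is \emph{trusted} while its load is less than $k$. To \emph{reset} the arc is to set its load to zero. Trees and forests in this paper consist of arcs with their directions ignored.

A local search runs at the beginning of a call. It receives a token $(c,x)$ with $x$ in range, a size limit $q\leq k$, and a forest $F$ not containing $x$. An \emph{offer} is a key $(c',v)$ where $c'$ is $c$ plus the length of a walk from $x$ to $v$. The offer is \emph{admissible} if it is below $B$ and $v$ is not past. In that case $v$ is in range.

The search builds a tree $T$ rooted at $x$, with $|T|\leq q$ vertices. The tree has a \emph{core}, which is a subtree that contains $x$ and has all its vertices in range. Arcs of $T$ outside the core are \emph{guessed}, and they must be trusted. The \emph{guessing depth} is the largest number of guessed arcs on a path from the root. The search may reset arcs whose ends are both in range, and it never raises a load. It ends in one of four ways.
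\begin{description}
\item[Exhaustion.] It lowers some labels to values of offers, with the following guarantee. If $c=\dist(x)$, then every $v$ with $\kappa(v)<B$ that has a shortest path through $x$ now has an exact label.
\item[Contact.] $T$ meets $F$ in exactly one vertex.
\item[Size.] $T$ is disjoint from $F$ and $|T|=q$.
\item[Early stop.] $T$ is disjoint from $F$ and $|T|<q$, with no guarantee on labels.
\end{description}
The simplest example is Dijkstra's algorithm restricted to admissible offers and stopped on contact or at $q$ discovered vertices. It guesses nothing. If its heap empties, the guarantee holds because all offers along the shortest paths in question are admissible.

\section{The bounded recursive search}\label{sec:recursion}
\subsection{The recursive procedure}
We use the following theorem of Sandlund and Zhang~\cite[Section 4]{SZ}. A Fibonacci heap with $h$ items supports extraction of its $r$ least items, unsorted, in amortized time $O(r(1+\log(h/r)))$. Insertion, melding and finding the minimum still take constant amortized time.

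A call $\calR(B,S,i)$ has a bound $B$, a level $0\leq i\leq\ell$, and a set $S$ of at most $A_i$ tokens, its \emph{sources}. It stops looping once it has settled $C_i$ vertices, where
\[
 A_i=2k\,2^{ik},\qquad C_i=\lceil\log N\rceil A_i .
\]
Each call owns a heap. An \emph{item} of the heap is a nonempty set of at most $2k$ tokens, keyed by its least token. To \emph{place} a token, insert it as a one-token item in the heap of the innermost active call whose bound exceeds it. Binary search on the call stack finds that call in $O(a)$ time. The top call is $\calR(\infty,\{(0,s)\},\ell)$.

\begin{algorithm}[ht]
\caption{Bounded recursion $\calR(B,S,i)$}\label{alg:rec}
\begin{algorithmic}[1]
\State Purge $S$.
\State If $i=0$, make each source an item. Otherwise form groups as in Section~\ref{sec:groups}, deferring some sources, and make each group an item.
\State Put the items in a new heap $\calD$.
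\While{$\calD\neq\varnothing$ and fewer than $C_i$ vertices have been settled since this call began}
  \If{$i=0$}
    \State Extract the least token, consume it, and place any new tokens.\label{line:base}
  \Else
    \State Pull (extract) the $\min\{|\calD|,2^{(i-1)k}\}$ least items.
    \State $b\gets$ the least key left in $\calD$, or $B$ if there is none.
    \State Move the tokens below $b$ from the pulled items into a new set $S'$.
    \State Run $\calR(b,S',i-1)$.
    \State Purge the pulled items and reinsert those that are nonempty.\label{line:purge}
  \EndIf
\EndWhile
\State $L\gets$ the least key in $\calD$, or $B$ if there is none.\label{line:advance}
\State Put the tokens deferred by this call in a list.
\While{the list is nonempty}\label{line:release}
  \State Take a token from the list. If it is below $L$, consume it and append any new tokens to the list. Otherwise place it.
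\EndWhile
\State Meld $\calD$ into the caller's heap, if there is a caller.
\end{algorithmic}
\end{algorithm}

Every pulled item contributes a token to $S'$, and $|S'|\leq A_{i-1}$. A call is \emph{full} if its heap is empty at line~\ref{line:advance}, so that it ends with $L=B$. Otherwise it is \emph{partial}.

\subsection{Forming the groups}\label{sec:groups}
We cannot afford a search from every source at every level. We therefore collect sources into bundles, in several tiers, and rebuild the lower tiers less often. Fix periods
\[
 k\geq\pi_1>\pi_2>\dots>\pi_\tau=1,\qquad \pi_j\mid\pi_{j-1},
\]
and put $q_j=\lceil k/\pi_j\rceil$. For each tier, a token carries a tag that names a bundle or is empty. New tokens have empty tags. When a token moves into $S'$ from an item that is not a group formed by the current call, all its tags are emptied, and we say that it \emph{starts a descent}. The initial token also starts a descent.

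A call at level $i\geq1$ runs \emph{pass $j$} for each $j$ with $\pi_j\mid\ell-i$, in increasing order of $j$. The pass acts on the purged sources that have not yet been deferred.
\begin{enumerate}
\item Divide these sources into \emph{parts} by their tier-$(j-1)$ tags. A source with an empty tag, and every source when $j=1$, is a part by itself. Start with an empty forest $F$.
\item For each part, take its tokens $(c,x)$ one at a time until an \emph{anchor} is found or none remain. If $x\in F$, then $x$ is the anchor. Otherwise run a local search with limit $q_j$. If it exhausts, \emph{defer} the token and remove it from the part. If it does not, then $x$ is the anchor. In that case add $T$ to $F$, and raise the load of each guessed arc by $\pi_j$ times the number of vertices below it in $T$.\label{step:search}
\item Add $k$ to the load of each guessed arc on a path of $F$ between two anchors.\label{step:ban}
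\item In each component of $F$, list the nonempty parts in depth-first order of their anchors. Scan the list and close a \emph{bundle} as soon as it has at least $q_j$ tokens, or when the list ends. Write its name in the tier-$j$ tags of its tokens.
\end{enumerate}
The \emph{groups} are the bundles of tier $\tau$. Each has at most $1+\sum_j(q_j-1)\leq2k$ tokens. Apart from its searches, a pass takes time linear in the number of sources and the size of $F$. Early stops will occur only in tier $\tau$.

\subsection{Correctness}
\begin{theorem}\label{thm:correct}
For any local search obeying Section~\ref{sec:rules}, the top call terminates and settles each reachable vertex once, with an exact label. Throughout the run, $L$ is nondecreasing and past vertices have exact labels.
\end{theorem}
\begin{proof}
Call a token \emph{waiting} if it is neither deferred nor in the list of line~\ref{line:release}. The steps of Algorithm~\ref{alg:rec} preserve three facts. The threshold $L$ is at most every active bound. Every waiting token is at least $L$. Every waiting token is held by the innermost active call whose bound exceeds it. In particular $L$ never decreases.

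We prove by induction on time that settled and past vertices have exact labels. Let $v$ be reachable and unsettled. On a shortest path to $v$, let $u$ follow the last settled vertex, or let $u=s$ if there is none. The token $\kappa(u)$ has been created. It still exists, since a purge cannot remove it and consuming it would settle $u$.

Suppose, outside the loop of line~\ref{line:release}, that a key $b$ is at most every active bound and every waiting token. If $\kappa(v)<b$, then $\kappa(u)<b$, so an active call has deferred that token. The exhaustion guarantee then shows that the label of $v$ is exact. Hence all vertices with key below $b$ have exact labels.

At line~\ref{line:base}, take $b$ to be the least token $(c,v)$. If $c>\dist(v)$, then the label of $v$ is exact and this token does not settle $v$. At line~\ref{line:advance}, take $b$ to be the new $L$. All past vertices then have exact labels, so the loop of line~\ref{line:release} also settles only vertices with exact labels. This completes the induction.

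Only the token $\kappa(v)$ can settle $v$. Thus each vertex is settled at most once and at most $M$ tokens are created. Every call removes a token, since a full call removes all its sources and a partial call settles a vertex. The run therefore terminates. The top call is full because $C_\ell>N$, and it leaves no token. By the second paragraph, no reachable vertex is left unsettled.
\end{proof}

A purge removes every waiting token at a past vertex. The purged sources of a call are therefore in range, as the local searches require.

\section{The cost of the recursion}\label{sec:cost}
Over the whole run, let $\nu_j$ be the number of anchors chosen in tier $j$, let $H_j$ bound the guessing depth in that tier, and let $z$ be the number of early stops.

\begin{proposition}\label{prop:cost}
For any local search obeying Section~\ref{sec:rules}, with early stops only in tier $\tau$:
\begin{enumerate}[label=(\roman*)]
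\item $O(M)$ searches exhaust;
\item the trees of all searches in tier $j$ have total size $O(Mq_j)$;
\item $\nu_1=O(Mq_1)$, and $\nu_j=O(jM\pi_{j-1}/\pi_j)$ for $j\geq2$;
\item there are $O(\sum_jH_j(M+\nu_j))$ resets of untrusted arcs;
\item the time spent outside the searches is $O(k(\tau M+z))$.
\end{enumerate}
\end{proposition}
The rest of this section proves the proposition.

\subsection{Partial calls and wrong guesses}
Let $\sigma$ be the total number of sources of partial calls. A partial call at level $i$ settles at least $C_i$ vertices, and calls at one level settle disjoint sets. Hence
\begin{equation}\label{eq:sigma}
 \sigma\leq(\ell+1)N/\log N=O(N/k).
\end{equation}
A token deferred by a full call is consumed by that call. So at most $M+\sigma$ searches exhaust, which proves (i). After starting a descent, a token can start another only if it survives a call of which it is a source. That call is partial, so there are at most $M+\sigma$ descents.

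For a full call $X$, let $V_X$ be the set of vertices in range at its beginning. These sets are disjoint for the full calls of one level. An arc \emph{straddles} $X$ if exactly one of its ends lies in $V_X$.

\begin{lemma}\label{lem:straddle}
If an arc straddles a full call $X$, it is never reset after $X$ begins. From then on, step~\ref{step:search} of the passes adds less than $3k$ to its load in total, and step~\ref{step:ban} applies to it at most once.
\end{lemma}
\begin{proof}
A reset requires both ends to be in range. In $X$ and its descendants, the vertices in range lie in $V_X$. In a call that begins after $X$ ends, all of $V_X$ is past. So there is no reset. The arc can be guessed only while its load is less than $k$. One application of step~\ref{step:search} adds at most $\pi_jq_j\leq2k$, and step~\ref{step:ban} makes the arc untrusted for good.
\end{proof}

Pass $j$ runs at $\lceil\ell/\pi_j\rceil\leq Dq_j$ levels. The sets $V_X$ of the full calls that run it therefore have total size at most $Mq_j$. With \eqref{eq:sigma}, this bounds the total number of sources in these passes by $O(Mq_j)$, and gives the bound on $\nu_1$.

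In a full call $X$, a tree vertex outside $V_X$ lies below a guessed arc that straddles $X$, and adds $\pi_j$ to its load. By Lemma~\ref{lem:straddle}, tier $j$ has at most $3kM/\pi_j\leq3Mq_j$ such occurrences. The trees added to a forest are disjoint except for one contact vertex each. The searches of partial calls and the exhausted searches number $O(M)$ and have size at most $q_j$. This proves (ii).

In tier $j$, step~\ref{step:search} adds total load at most $\pi_jH_j\cdot O(Mq_j)=O(kH_jM)$. If step~\ref{step:ban} applies to a guessed arc of a tree $T$, then below that arc in $T$ there is an anchor or a vertex shared with another tree. There are at most $3\nu_j$ such pairs of a tree and a vertex: one for each anchor, in the first tree containing it, and two for each contact. Each pair accounts for at most $H_j$ arcs. The total load ever added is thus $O(k\sum_jH_j(M+\nu_j))$. Resetting an untrusted arc removes load at least $k$, which proves (iv).

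\subsection{Splitting of bundles}
Order the vertices by $\kappa$. Cut this order at the values that $L$ takes when calls of level at least $i$ begin or end. The pieces are the \emph{level-$i$ classes}; for $i<0$ use those of level zero. Lower levels refine higher ones. For a full call $X$ at level $i$, the set $V_X$ is empty or is one level-$i$ class. For a set $P$ of tokens, let $\chi_i(P)$ count the level-$i$ classes that contain their vertices. Put $\Sigma_0=0$ and
\[
 \Sigma_j=\sum_P\chi_{i(P)-\pi_j}(P),
\]
where $P$ ranges over the tier-$j$ bundles as they are formed and $i(P)$ is the level of the call forming $P$.

\begin{lemma}\label{lem:split}
We have $\Sigma_j=O(jM)$ for $j<\tau$, and $\Sigma_\tau=O(\tau M+z)$.
\end{lemma}
\begin{proof}
Bundles of partial calls contribute at most $\sigma$ to $\Sigma_j$. Consider a bundle $P$ formed by a full call $X$ at level $i$, and put $i'=i-\pi_j$. Each of its parts contains a token at its anchor, so
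\begin{equation}\label{eq:three}
 \chi_{i'}(P)\leq1+e(P)+\sum_{\text{parts }Q\text{ of }P}\bigl(\chi_{i'}(Q)-1\bigr),
\end{equation}
where $e(P)$ counts the consecutive pairs of anchors of $P$ that lie in different level-$i'$ classes. We sum the three terms over tier $j$.

Each forest component yields at most one bundle with fewer than $q_j$ tokens. Its first tree has $q_j$ vertices or stopped early. By (ii) and the count of sources, there are $O(M)$ bundles, plus at most $z$ if $j=\tau$.

For a pair counted by $e(P)$, follow the forest path from the first anchor and charge the first arc that leaves its level-$i'$ class. In one pass, the paths between consecutive anchors use each arc at most twice. A charged arc has an end in $V_X$. If both ends are there, they share a level-$i$ class but not a level-$i'$ class, and this holds for only one full call that runs pass $j$. Otherwise the arc straddles $X$. It is then guessed and step~\ref{step:ban} applies to it, which happens once by Lemma~\ref{lem:straddle}. Thus $\sum e(P)=O(M)$.

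One-token parts contribute nothing to the last term of \eqref{eq:three}. Every other part is a subset of a tier-$(j-1)$ bundle $P_0$ formed at a level $r$ with $r-\pi_{j-1}<i\leq r$. The parts of $P_0$ in different full calls of level $i$ lie in different level-$i$ classes. Together they contribute at most $\chi_{i-\pi_j}(P_0)-\chi_i(P_0)$. Summing over $i=r,r-\pi_j,\dots$ gives at most $\chi_{r-\pi_{j-1}}(P_0)$.

Hence $\Sigma_j\leq\Sigma_{j-1}+O(M)$, with an additional $z$ when $j=\tau$.
\end{proof}

A tier-$(j-1)$ bundle $P_0$ formed at level $r$ supplies parts to pass $j$ at no more than $\pi_{j-1}/\pi_j$ levels. At each of them it supplies at most $\chi_{r-\pi_{j-1}}(P_0)$ parts to full calls. During one descent, a token enters pass $j$ with an empty tier-$(j-1)$ tag at most $\pi_{j-1}/\pi_j$ times. Therefore
\[
 \nu_j\leq(\pi_{j-1}/\pi_j)(\Sigma_{j-1}+M+\sigma)+\sigma,
\]
which proves (iii).

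For (v), we count pulled items. Pulling an item that is not a group of the current call starts a descent, so this happens at most $M+\sigma$ times. At most $\sigma$ pulled items feed partial children. Now suppose that a level-$i$ call pulls its own group $P$ and the child is full, with bound $b$. The least token of $P$ was at a vertex with $\kappa<b$. After line~\ref{line:purge}, all remaining tokens of $P$ are at vertices with $\kappa\geq b$. Since the level-$(i-1)$ classes are cut at $b$, there are at most $\chi_{i-1}(P)$ such pulls. By Lemma~\ref{lem:split}, $O(\tau M+z)$ items are pulled in all.

At a pull, the heap has at most $A_i+DC_i=2^{(i-1)k}\cdot2^{O(k)}$ items, because $k\geq a$. Each pulled item therefore costs $O(k)$, including the scans of its tokens and the setup of the child. A base extraction, a placement and the start of a descent each cost $O(k)$, and there are $O(M)$ of them. The passes cost $O(\sum_jMq_j)=O(Mk)$ outside their searches. This proves (v) and Proposition~\ref{prop:cost}.

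\section{Reusable queues and the sparse engine}\label{sec:sparse}
In this section $D=3$. At most two arcs leave each vertex, and $\log k\leq a=O(\log k)$.

\subsection{A queue for repeated searches}
Fix a digraph on at most $k$ numbered vertices, with fixed arc lengths and at most two numbered arcs leaving each vertex. Consider a priority queue whose elements are pairs of a value and a vertex, with ties in value broken by insertion time. Its operations are:
\begin{itemize}
\item \textsc{Enter}, which inserts a given vertex with an arbitrary value;
\item \textsc{Extract}, which removes and returns the least element;
\item \textsc{Extend}, which takes the last extracted element $(c,u)$ and the number of an arc $(u,v)$, and inserts $(c+w(u,v),v)$, at most once per element and arc;
\item \textsc{Clear}, which returns the queue to its empty state.
\end{itemize}
Give \textsc{Enter} weight $a$ and each other operation weight one.

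\begin{lemma}\label{lem:queue}
Suppose that each stretch of operations up to the next \textsc{Clear} has weight at most $ka$. With a table that depends only on $N$ and is built in $N^{o(1)}$ time, any sequence of total weight $W$ takes $O(W+ka)$ time. The least element can be read in constant time, and a cleared queue occupies $O(1)$ words.
\end{lemma}
\begin{proof}
Divide the sequence into epochs. An epoch ends at the first \textsc{Clear} at which its weight is at least $ka$, so its weight is at most $2ka$. It suffices to run each epoch in $O(ka)$ time.

A \emph{history} is a sequence of operations of weight at most $2ka$, with the values omitted, together with the rank in the queue that each inserted element receives. It is \emph{feasible} if some digraph as above, with some real lengths and entered values, produces it. We claim that there are $2^{O(ka)}$ feasible histories.

The operations can be written in $O(ka)$ bits, and so can the digraph. The inserted elements form a forest, whose roots are the entered elements and whose edges are the extensions. Its shape, with the roots in order of entry and the edges marked by arc numbers, takes two bits per element. We do not record when the other elements were inserted. These data express the value of each forest node as a linear form in the arc lengths and entered values. There are at most $2ka$ forms in at most $4k$ variables.

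A family of $h$ linear forms in $p$ variables has at most $\sum_{i\leq p}2^i\binom hi\leq(2h+1)^p$ sign patterns. Applying this to the pairwise differences shows that the node values have at most $(2ka)^{8k}=2^{O(ka)}$ weak orders. Given the operations, the forest and this order, one can replay the epoch and recover every rank. This proves the claim.

We now use Fredman's weighted binary search~\cite{Fredman}. Arrange the feasible histories in a trie, and let $\omega(h)$ be the number of nodes in the subtree of $h$. For an insertion at $h$, let $h_1,\dots,h_r$ be its feasible outcomes in order of rank. By Gilbert and Moore~\cite{GM}, there is a binary search tree with these leaves in which $h_i$ has depth at most $\log(\omega(h)/\omega(h_i))+2$. Each test compares the new value with one element of the queue, and $h$ determines which one. The history also determines the least element.

The table stores the trie, these search trees and the indices of these elements. The queue stores its trie node and a growing array of the elements inserted since the last \textsc{Clear}. Over an epoch the logarithms telescope, so there are at most $\log\omega(\text{root})+4ka=O(ka)$ tests, each taking constant time. Appendix~\ref{app:tables} builds the table.
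\end{proof}

\subsection{The local search}
Partition the vertices into \emph{regions} of at most $k$ vertices, initially singletons. An arc is \emph{crossing} if its ends lie in different regions and \emph{internal} otherwise. A region created during the run receives a queue from Lemma~\ref{lem:queue} for the subgraph it induces. It keeps this queue when it later loses vertices. An initial region has no internal arcs and uses a list of constant size.

Put $J=\lceil k/a^2\rceil$. The search has size limit $k$ and keeps local labels $\delta$, initially infinite. It \emph{accepts} an admissible offer $(c',v)$ if $c'<\delta(v)$. It then sets $\delta(v)=c'$, inserts the offer in the queue of $v$'s region, and attaches $v$ to $T$ by the offering arc if $v$ is new. It stops at once on contact or when $|T|=k$.

A main Fibonacci heap holds the regions with nonempty queues, keyed by their least values, and some crossing arcs. The search begins by accepting its token with \textsc{Enter}. It then repeatedly extracts the minimum of the main heap.
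\begin{itemize}
\item An extracted region takes a \emph{turn}. It performs $a$ queue extractions, or fewer if its queue empties, and returns to the main heap if the queue is nonempty. An extracted element $(c',u)$ with $c'=\delta(u)$ is \emph{scanned}: each arc leaving $u$ makes an offer. An admissible offer on an internal arc is tested at once and, if accepted, inserted by \textsc{Extend}. An admissible offer on a crossing arc inserts that arc in the main heap with the offered value, or decreases its key.
\item An extracted crossing arc is \emph{delivered}. Its offer is tested and, if accepted, inserted by \textsc{Enter}.
\end{itemize}
Letting a region run ahead for a fixed number of steps is an idea of Henzinger, Klein, Rao and Subramanian~\cite{HKRS}.

If the main heap empties, the search exhausts and sets $\lab(v)\gets\min\{\lab(v),\delta(v)\}$ on $T$. Every vertex of $T$ has then been scanned with its final local label, so induction along a shortest path gives the exhaustion guarantee.

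After the $J$th delivery, a search that has not stopped abandons its heaps and \emph{widens} $T$, whose present vertices form the core. It resets the delivered arcs and repeats the following round, which is ball growing as in~\cite{Awerbuch}. Let $\partial$ be the set of trusted arcs with exactly one end in $T$.
\begin{itemize}
\item If $|\partial|\leq J/2$, make the vertices of $T$ a new region and stop early.
\item Otherwise attach the outer ends of these arcs to $T$ one at a time, each by a guessed arc of $\partial$. Stop on contact or when $|T|=k$.
\end{itemize}
However it ends, the search clears the queues it used.

\begin{lemma}\label{lem:sparse-search}
The search delivers each arc at most once and has guessing depth $O(a^2)$. If queue operations are charged their weights, it takes $O(|T|+k/a)$ time.
\end{lemma}
\begin{proof}
Let $\mu$ be the key last extracted from the main heap. Every offer that is still waiting, or is made later, has value at least $\mu$. Successive scans of a vertex have strictly decreasing values. When $(u,v)$ is delivered, $\mu$ exceeds the value of the last scan of $u$. So $u$ is never scanned again, and the arc is not delivered again.

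Call a scan \emph{premature} if the local label of its vertex later decreases. Call a turn \emph{poor} if it contains a premature scan or has fewer than $a$ extractions. We claim that a region cannot take another turn after a poor one until it receives an \textsc{Enter}. This is clear if the queue emptied or the search stopped. Otherwise let the turn scan $u$ prematurely with value $c'$. For the rest of the turn, all values in the queue are at least $c'$. If the next turn came with no \textsc{Enter} in between, it would have $\mu\geq c'$, and $\delta(u)$ could never decrease. This proves the claim.

The first turn of each region follows an \textsc{Enter}, and there are at most $J+1$ of these operations. Hence there are at most $J+1$ poor turns and at most $|T|+a(J+1)$ scans. The queue operations therefore have total weight $O(|T|+aJ)$, and there are $O(|T|/a+J)$ turns. The main heap has $O(k)$ items, so an extraction from it costs $O(a)$ and its other operations cost $O(1)$. The total is $O(|T|+aJ)=O(|T|+k/a)$.

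Widening is a breadth-first search and takes $O(|T|)$ time. Each completed round attaches more than $J/6$ vertices, so there are at most $6a^2+1$ rounds.
\end{proof}

The queue operations of one search have weight $O(k)$. For large $N$ this is at most $ka$, as Lemma~\ref{lem:queue} requires.

\subsection{The sparse bound}
\begin{proof}[Proof of Theorem~\ref{thm:main}, part 1]
Take $\tau=2$, $\pi_1=a$ and $\pi_2=1$. In tier 1 use Dijkstra's algorithm with a binary heap. Then $H_1=0$, and by Proposition~\ref{prop:cost}(ii) these searches cost $O(aMq_1)=O(Mk)$.

In tier 2 use the search above. By Proposition~\ref{prop:cost}(i)--(iii), there are $O(aM)$ such searches, with total size $O(Mk)$. By Lemmas~\ref{lem:queue} and~\ref{lem:sparse-search}, they cost $O(Mk)$, plus $O(ka)$ for each of the $z$ regions created.

To bound $z$, let $\Phi$ be the number of trusted crossing arcs. Initially $\Phi\leq M$. Raising a load cannot increase $\Phi$. Resetting an untrusted arc increases it by at most one, and Proposition~\ref{prop:cost}(iv) allows $O(a^3M)$ such resets. When a region is created, the $J$ delivered arcs are trusted and crossing, and they become internal. An arc that becomes crossing has exactly one end in the new region, so at most $J/2$ such arcs are trusted. Thus $\Phi$ drops by at least $J/2$, and
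\[
 z=O(a^3M/J)=O(a^5M/k).
\]
The regions cost $O(a^6M)=O(Mk)$ in total. The remaining work is $O(Mk)$ by Proposition~\ref{prop:cost}(v).

The whole run creates $O(N)$ tokens, items, bundles and regions. A region occupies $O(1)$ words between searches, and each vertex records its region and its number there. Passes do not overlap in time, so they share scratch arrays and clear only the entries they touched. The space is therefore $O(N)$.
\end{proof}

\section{Merged lists and the intermediate-density engine}\label{sec:dense}
Assume \eqref{eq:range}. We can now afford factors $a^{O(1)}$, so heaps are no obstacle. The difficulty is that a search on $k$ vertices may meet $k\min\{k,D\}$ arcs, most of them leading to vertices it has already reached.

In this section a \emph{region} is a set of arcs on at most $2k$ vertices. Regions partition the arcs and may share vertices. Initially each arc is a region. A region may lose arcs but never gains any.

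\subsection{Merging adjacency lists}
The \emph{norm} of an integer linear form is the sum of the absolute values of its coefficients. The sign of a form of norm $K$ can be tested with $O(K)$ additions and one comparison. We use the following case of a theorem of Kane, Lovett and Moran~\cite{KLM}.

\begin{theorem}[\cite{KLM}]\label{thm:klm}
For $p\geq1$ and $K\geq2$, there is a deterministic decision tree of depth $p\,(K\log 2p)^{O(1)}$ that determines, at any point of $\mathbb R^p$, the signs of all integer linear forms of norm at most $K$. It tests only signs of integer forms of norm at most $2K$.
\end{theorem}

\begin{lemma}\label{lem:merge}
There are an absolute constant $\gamma$ and a table, built in time $2^{O(k^2a^\gamma)}$, with the following properties. A region with $p$ arcs can be prepared in $p\,a^{O(1)}$ time. Afterwards, any \emph{batch} of $r$ of its vertices $u$, with arbitrary values $c_u$, can be processed in $r\,a^{O(1)}$ time. For a processed batch, one lookup returns the arc $(u,v)$ that minimizes the key $(c_u+w(u,v),v)$, with $u$ in the batch and with any given bit masks of arcs and heads excluded.
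\end{lemma}
\begin{proof}
We construct shallow decision trees whose tests have norm $a^{O(1)}$; Appendix~\ref{app:tables} turns them into a table. Put $g=2\lceil\log2k\rceil$ and $Q=2(g+1)^2$. Let $\mathcal W$ be the set of integer forms of norm at most $2(g+1)Q$ in the arc lengths of the region. Then $\log|\mathcal W|\leq a^{O(1)}$. The preparation uses Theorem~\ref{thm:klm} to determine the weak order of $\mathcal W$.

For a batch, it suffices to determine the signs of the forms
\[
 h=\bigl(c_u+w(u,v)\bigr)-\bigl(c_{u'}+w(u',v')\bigr),\qquad u\neq u'.
\]
There are at most $p^2$ of them. Regard $h$ as an edge $uu'$ of a multigraph on the batch. To \emph{examine} a set $E$ of these edges, determine the weak order of
\[
 \mathcal W\cup\{jh:h\in E,\ j\in\mathbb Z,\ |j|\leq Q\}.
\]
Binary insertion does this with $|E|\,a^{O(1)}$ tests. An outcome \emph{determines} a sign if that sign is the same at all points giving this outcome.

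\emph{Claim.} At every point, every set $E$ has a subset $E'$ of at most $2r$ edges whose examination determines all signs in $E$.

Scan $E$ by increasing absolute value. As in the greedy spanner~\cite{ADDJS}, put an edge in $E'$ unless its ends are already joined by a path of at most $g$ edges of $E'$. A multigraph with $r$ vertices and more than $2r$ edges has a subgraph of minimum degree at least three, and hence a cycle of length at most $2\lceil\log r\rceil\leq g$. So $|E'|\leq2r$.

The signs in $E'$ are determined because $0\in\mathcal W$. An omitted edge $h$ can be written as $y_0+y_1+\dots+y_t$ with $t\leq g$. Here $y_1,\dots,y_t$ are the edges of its path, with suitable signs, and $y_0$ is a form of norm at most $2(g+1)$ in the arc lengths alone. The outcome identifies a term attaining $\mu=\max_i|y_i|$ and gives its sign. If $\mu=0$, it determines that $h=0$. Otherwise it determines the integers $\lfloor Qy_i/\mu\rfloor$, and so confines $Qh/\mu$ to an interval of length $g+1$. At the actual point, $|y_i|\leq|h|$ for $i\geq1$, so $\mu\leq(g+1)|h|$ and $|Qh/\mu|\geq2(g+1)$. The interval therefore excludes zero. This proves the claim.

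Now let $E_0$ be the set of edges whose signs are still unknown. For each $E'\subseteq E_0$ of size at most $2r$ and each outcome of examining $E'$, consider the edges of $E_0$ whose signs that outcome does not determine. There are at most $2^{r\,a^{O(1)}}$ such sets. Call one large if it contains more than half of $E_0$. In any family of large sets, some edge belongs to at least half of them. Choosing such edges repeatedly gives a set $E\subseteq E_0$ of size $r\,a^{O(1)}$ that meets every large set.

Examine $E$. This reveals the outcome for the subset $E'$ of the claim. The edges left undetermined by that outcome avoid $E$, so they are at most half of $E_0$. After $O(\log 2p)$ such rounds, all signs are known.
\end{proof}

By \eqref{eq:parameters} and \eqref{eq:range}, $k^2a^\gamma=O((\log N)/a)$. The table therefore costs $N^{o(1)}$.

\subsection{The local search}
To list new neighbors quickly we use random colors, as in color-coding~\cite{AYZ}. Give each vertex an independent uniform color from a set of $2^{8a}$ colors. This is our only use of randomness. Each vertex stores a packed list with one field per incident arc, holding the color of the other end if the arc is trusted. A search stores a packed list of at most $k$ colors. By \eqref{eq:range}, the two lists have $O((D+k)a)=o(\log N)$ bits. One lookup in a table of size $N^{o(1)}$ thus finds a trusted arc whose color is absent from the search's list, if there is one.

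Each vertex also keeps its outgoing arcs, ordered by length and then by head, in one balanced tree per region. A further tree holds the least arc of each region. An update costs $O(a)$. An arc whose head is found to be past is \emph{deleted}: it leaves its region and is never again treated as trusted. It could never make an admissible offer again.

The search keeps a set $Y$ of \emph{claimed} vertices and the list of their colors. It stops as soon as $Y$ meets $F$ or has $q$ vertices. It runs Dijkstra's algorithm, beginning by reaching $x$ with the value of its token. To \emph{reach} a vertex $u$ with value $\delta(u)$:
\begin{enumerate}
\item Claim $u$.
\item While a trusted arc at $u$ leads to a color absent from $Y$, claim its other end.
\item Go through the least arcs leaving $u$ in the various regions, in increasing order, while their offers are below $B$. If the head of an arc is past, delete the arc; the next arc of its region then takes its proper place in the order. Otherwise reset the arc, claim its head, and \emph{add} $u$ to its region with value $\delta(u)$.
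\end{enumerate}
The vertices added to a region during this search are kept in batches of distinct power-of-two sizes. Two batches of equal size are united and processed again. By Lemma~\ref{lem:merge}, this costs $a^{O(1)}$ per addition, amortized. Each region has a mask of excluded heads, empty at the start of the search. Its least offer, over its remaining arcs and non-excluded heads, is recomputed from its $O(a)$ batches after each change. A binary heap holds these least offers.

Between reachings, the search selects the least offer in the heap. If there is none below $B$, it exhausts and sets $\lab(v)\gets\min\{\lab(v),\delta(v)\}$ at each reached vertex. Otherwise let the offer come from the arc $(u,v)$ of a region $R$. Exclude $v$ in $R$. If $v$ is past, delete the arc. If not, reset the arc, and reach $v$ unless it has been reached already.

The search skips only offers that are not below $B$ or whose heads are past or reached. It therefore has the exhaustion guarantee. The core of $T$ consists of the reached vertices and the arcs that reached them. Every other claimed vertex hangs from the core by the trusted arc that claimed it, so the guessing depth is at most one. There are no early stops.

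\emph{Forming a region.} When the search ends, in any way, let $U$ be the set of reached vertices for which all three steps were completed. Let $t$ count the pairs $(v,R)$ with $v\in U$ such that the search reset an arc of $R$ incident with $v$. If $t\geq4|Y|$, form the set $Y^+$ consisting of $Y$ and all ends of trusted arcs at $U$. Abandon this attempt as soon as $Y^+$ has $2|Y|$ vertices. Otherwise move all undeleted arcs with both ends in $Y^+$ into a new region, and prepare it.

\begin{lemma}\label{lem:dense-search}
Apart from $a^{O(1)}$ per deleted arc, a search takes $(|Y|+t)\,a^{O(1)}$ time, and $t\leq2|Y|^2$. An attempt to form a region takes a further $|Y|^2a^{O(1)}$ time.
\end{lemma}
\begin{proof}
Each pair $(v,R)$ accounts for at most one addition of $v$ to $R$ and at most one selection from $R$ with head $v$. At most one reached vertex lies outside $U$. It accounts for at most one selection and $|Y|$ additions, since these claim distinct heads. Each iteration of step 2 enlarges $Y$. This gives the time bound. Every reset arc has both ends in $Y$, so $t\leq2|Y|^2$.

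An attempt inspects $O(|Y|)$ trusted arcs at each vertex of $U$ before it finishes or is abandoned. The arcs inside $Y^+$ are found by $O(|Y|^2)$ binary searches in adjacency arrays sorted by head. Moving them and preparing the region costs $a^{O(1)}$ per arc.
\end{proof}

\begin{lemma}\label{lem:color}
There is a set of \emph{unlucky} vertices, depending only on the graph and the colors, such that attempts are abandoned only in searches with unlucky roots. Each vertex is unlucky with probability at most $1/k^2$.
\end{lemma}
\begin{proof}
Call $x$ unlucky if, for some $1\leq r\leq k$, it lies in a weakly connected set of $2r$ vertices with at most $r$ colors. A trusted arc at $U$ was either covered by step 2 or reset later in the search. Hence $Y^+$ has only colors that occur in $Y$. It is weakly connected and contains the root, so it can reach $2|Y|$ vertices only if the root is unlucky.

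At most $D^{4r}$ weakly connected sets of size $2r$ contain $x$, since each is traced by a walk around a spanning tree. In a set with at most $r$ colors, at least $r$ vertices repeat an earlier color. For a fixed set this has probability at most $2^{2r}(2k/2^{8a})^r$. As $k,D\leq\log N\leq2^a$, the union bound gives $\sum_{r\geq1}(8/\log^3N)^r\leq1/k^2$.
\end{proof}

\subsection{The intermediate-density bound}
\begin{proof}[Proof of Theorem~\ref{thm:main}, part 2]
Let the periods be all powers of two that are at most $k$, so $\tau=O(a)$ and $q_1\leq2$. Use the search above in every tier. By Theorem~\ref{thm:correct}, the output is correct for every coloring. By Proposition~\ref{prop:cost}, the sets $Y$ have total size $O(Mk)$, there are $O(a^2M)$ resets of untrusted arcs, and the work outside the searches is $O(aMk)$.

Initialization and deletions cost $Ma^{O(1)}$. By Lemma~\ref{lem:dense-search}, the searches with $t<4|Y|$ cost $Mk\,a^{O(1)}$. Every other search costs $|Y|^2a^{O(1)}$, including its attempt.

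For the successful attempts, let $\Phi$ count the pairs $(v,R)$ such that $R$ contains a trusted arc incident with $v$. Initially $\Phi\leq M$. Deletions and raised loads cannot increase $\Phi$, and resetting an untrusted arc increases it by at most two. At the end of a search, its $t$ pairs are counted in $\Phi$. A successful attempt moves every trusted arc at $U$ into the new region, so all these pairs disappear. It creates fewer than $2|Y|$ pairs. Thus $\Phi$ drops by at least $2|Y|$. The successful attempts therefore have $\sum|Y|=O(a^2M)$, and they cost $Mk\,a^{O(1)}$ because $|Y|\leq k$.

Partial calls run at most $\tau\sigma=O(aN/k)$ searches. A vertex is the root of at most $\tau\ell$ searches in full calls, one per level and tier. By Lemma~\ref{lem:color}, the searches with abandoned attempts have expected total cost
\[
 \bigl(aN/k+N\tau\ell/k^2\bigr)\,k^2a^{O(1)}=Mk\,a^{O(1)}.
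\]
With Section~\ref{sec:driver}, this proves \eqref{eq:dense}.
\end{proof}

\section{Comparison with earlier bounds}\label{sec:compare}
For $m=\Theta(n)$, the bound \eqref{eq:sparse} saves a factor $(\log\log n)^{1/4}$ over~\cite{GZ}. For $3\leq d=O(\log\log n)$, the leading term in~\cite{GZ} is
\[
 m\sqrt{\log n}\cdot\Theta\!\left(\Bigl(\sqrt{(\log\log n)/d}+\log(2+d)\Bigr)^{1/2}\right).
\]
The second factor tends to infinity uniformly in $d$, so \eqref{eq:sparse} is of smaller order throughout that range.

Grishin and Zabokritskiy improve on \eqref{eq:dmsy} for $d\geq3$ when $d\log(2+d)=o(\log\log n)$. They ask about the rest of their range and about the storage required. Our deterministic bound improves on \eqref{eq:dmsy} for all $1\leq d=o(\log\log n)$, matches it at larger densities, and uses linear space.

Up to powers of $\log\log n$, the bound \eqref{eq:dense} saves a factor $\sqrt d$ over \eqref{eq:dmsy} and a factor $((\log n)/d)^{1/6}$ over \eqref{eq:chd}. For a suitable constant $C'$, it is of smaller order than both, and than Dijkstra's bound, whenever
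\[
 (\log\log n)^{C'}\leq d\leq\log n/(\log\log n)^{C'}.
\]
In Corollary~\ref{cor:powers}, the exponent falls by $\min\{\alpha/2,(1-\alpha)/6\}-o(1)$. The gain is largest at $\alpha=1/4$.

Cai~\cite{Cai} measures a rooted digraph by the least worst-case number $K$ of comparisons and additions used by a program specialized to it. His active-core reduction takes $O(n+m+K)$ time and leaves an SSSP instance with $O(K+1)$ vertices and arcs. Applying \eqref{eq:sparse} to that instance gives time $O(n+m+K\sqrt{\log(K+2)})$ in his model. This removes the iterated-logarithm factors from his bound, including the factor $\exp(O(\log^*K))$ about which he asks.

For undirected graphs much more is known: Gholami and Hajiaghayi~\cite{GH} obtain expected time $O(m+n\log\log\log n)$.

\section{Conclusion}\label{sec:conclusion}
Directed SSSP with nonnegative real weights takes $O(n+m\sqrt{\log n})$ deterministic time. With randomization, $m\sqrt{\log n}$ can be replaced by $m+\sqrt{mn\log n}$, up to a power of $\log\log n$.

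We have not obtained $o(n\sqrt{\log n})$ time for $m=\Theta(n)$. In our recursion, $\Theta(n)$ searches may exhaust after reaching about $k$ vertices each. A further gain along these lines would have to certify exhaustion without visiting those vertices. We also leave open whether \eqref{eq:dense} holds deterministically, and whether it holds with $C=0$.

\appendix
\section{Construction of the tables}\label{app:tables}
Both tables are built without looking at the input weights. We use the fact that feasibility of a system of linear inequalities with integer coefficients can be decided in polynomial time~\cite{Khachiyan}. Our systems are homogeneous, so a strict inequality $f>0$ can be replaced by $f\geq1$. Simulating the integer arithmetic bit by bit adds only polynomial overhead.

\emph{The table of Lemma~\ref{lem:queue}.} Enumerate all triples of a digraph, a sequence of operations and a sequence of ranks. Each of the at most $2ka$ ranks has $O(a)$ bits, so there are $2^{O(ka^2)}$ triples. A triple expresses each inserted value as a linear form, and its ranks impose $k^{O(1)}$ inequalities with coefficients $O(ka)$. Testing these systems identifies the feasible histories. The trie, its subtree sizes and the search trees are then computed in time polynomial in the size of the trie. The total is $2^{O(ka^2)}=N^{o(1)}$, since $k=O(\sqrt{\log N})$.

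\emph{The table of Lemma~\ref{lem:merge}.} Number the vertices of a region in the order of their identifiers. There are $2^{O(k^2)}$ digraphs on at most $2k$ numbered vertices, and $2^{O(k)}$ batches in each. The decision trees in the proof have depth at most $k^2a^{O(1)}$, and each test is one of $2^{a^{O(1)}}$ forms. So there are only $2^{k^2a^{O(1)}}$ transcripts of tests and answers of the relevant length.

For each transcript, linear programming decides whether it is feasible and whether it determines all required signs. A minimax computation over the transcripts then finds a decision tree of least depth. Do this first for the preparation of each digraph. Then do it for each leaf of that tree and each batch, taking the transcript of the leaf as known. The proof of Lemma~\ref{lem:merge} bounds the depths of the trees found.

A leaf of a batch tree determines the order of all keys $(c_u+w(u,v),v)$. For each such leaf and each of the $2^{O(k^2)}$ pairs of masks, store the first arc that is not excluded. The whole construction takes time $2^{O(k^2a^\gamma)}$ for an absolute constant $\gamma$.

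\end{document}
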